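\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{note}{Note}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\title{Bispectral Darboux Transformations:\\ The General Case}
\author{Claude}
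\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper classifies the scalar bispectral ordinary differential operators and their eigenfunctions, with no restriction on order, rank or singularities. Each such operator is a Darboux transformation of a polynomial in a basic operator. The basic operators are the images of a Bessel operator, or of the coordinate, under automorphisms of a generalized Weyl algebra; they include the generalized Airy operators. The Darboux transformations are given explicitly by their kernels. It follows that the ad-condition is equivalent to bispectrality, and that a maximal bispectral algebra of any rank has a rational spectral curve with only cusps.
\end{abstract}

\section{Introduction}

A non-zero function $\psi(x,z)$ is called \emph{bispectral} if there are ordinary differential operators $L$, $\Lambda$ and non-constant functions $f$, $\theta$ with
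\begin{equation}\label{bisp}
L(x,\pa_x)\psi=f(z)\psi,\qquad \Lambda(z,\pa_z)\psi=\theta(x)\psi .
\end{equation}
The operator $L$ is then called bispectral as well. The property survives a change of the variable $x$, a change of the variable $z$, and multiplication of $\psi$ by non-zero functions of $x$ or of $z$. Objects related by these operations will be called \emph{equivalent}. Duistermaat and Gr\"unbaum \cite{DG} asked for all bispectral operators and found those of order two. They also showed that \eqref{bisp} implies the \emph{ad-condition}
\begin{equation}\label{adcond}
(\ad L)^m\theta=0\quad\text{for some }m .
\end{equation}

The \emph{rank} of a commutative algebra of differential operators is the greatest common divisor of the orders occurring in it. In rank one the problem was settled by Wilson.

\begin{theorem}[Wilson \cite{W}]\label{wilson}
A maximal commutative algebra of rank one is bispectral exactly when its spectral curve is rational and all its singular points are cusps.
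\end{theorem}

In higher rank there are many constructions. Kasman and Rothstein \cite{KR} proved the bispectrality of the Darboux transformations of a generalized Airy operator defined by first order conditions at distinct points. They conjectured a description of all bispectral Darboux transformations of such an operator. Independently, Bakalov, Horozov and Yakimov \cite{BHY1} proved bispectrality for all polynomial Darboux transformations of Airy and Bessel operators. They then found further examples by applying automorphisms of the Weyl algebra and of its Bessel analogues \cite{BHY2,BHY3}.

Results in the opposite direction have needed extra hypotheses on $L$. They cover operators that are Fuchsian at infinity \cite{HM}, operators with polynomial coefficients \cite{H2}, operators of prime order \cite{H1}, and operators with coefficients bounded at infinity whose rank equals their order \cite{H1}. Horozov \cite{H1} posed the problem of showing that the known constructions give all bispectral operators, and recorded the belief that \eqref{adcond} is equivalent to bispectrality. We prove both statements here.

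The construction is as follows. Let $\cD:=\C(t)[\pa_t]$ and $D:=t\pa_t$. Call a polynomial \emph{non-resonant} if no two of its roots differ by a non-zero integer. Given a monic non-resonant polynomial $v$ of degree $d\ge1$, put
\begin{equation}
Y:=t^{-1}v(D),\qquad \cB=\cB_v:=\text{the subalgebra of $\cD$ generated by }t,\ D,\ Y .
\end{equation}
In the variable $x=t^{1/d}$, $Y$ is a constant multiple of a Bessel operator of order $d$. For $v(D)=D$ we have $Y=\pa_t$, and $\cB$ is the Weyl algebra. Let $\Gamma$ be the group of automorphisms of $\cB$ generated by all $\exp\ad p(t)$ and $\exp\ad p(Y)$, where $p$ is a polynomial.

\begin{definition}
A \emph{basic pair} $(M,H)$ is the image of $(t,D)$ or of $(Y,-D)$ under an element of $\Gamma$, provided that $M$ has positive order. We call $M$ a \emph{basic operator}. An \emph{eigenfunction} of the pair is a non-zero solution $\varphi(t,s)$ of
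\begin{equation}\label{basic}
M\varphi=s\varphi,\qquad H\varphi=-s\pa_s\varphi .
\end{equation}
\end{definition}

For example, when $v(D)=D$ the operators $\exp\ad p(\pa_t)\,(t)=t+p'(\pa_t)$ give the generalized Airy operators, up to sign. As in \cite{KR}, for non-zero $P\in\cD$ we set
\begin{equation}
R_{P,M}:=\{p\in\C[s]\mid Pp(M)\in\cD P\},\qquad
\cR_{P,M}:=\{Pp(M)P^{-1}\mid p\in R_{P,M}\}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $(M,H)$ be a basic pair, let $\lambda_1,\dots,\lambda_n\in\C$ and $b_1,\dots,b_n\in\cB$ be arbitrary, and let $P$ be the monic differential operator with
\begin{equation}\label{kernel}
\ker P=\sum_{i=1}^n b_i\ker(M-\lambda_i).
\end{equation}
Then $P\in\cD$. The pair has an eigenfunction $\varphi$, and for any such $\varphi$ the function $P\varphi$ is bispectral. It is a common eigenfunction of $\cR_{P,M}$, which has rank $\ord M$.
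\item Every bispectral function is equivalent to one of these functions $P\varphi$.
\item Let $L$ be an operator of positive order satisfying \eqref{adcond} for some non-constant function $\theta$. Then the algebra of all differential operators commuting with $L$ is equivalent to one of these algebras $\cR_{P,M}$. In particular, $L$ is bispectral.
\end{enumerate}
\end{theorem}

Apart from the description \eqref{kernel}, part 1 is the method of \cite{BHY2}. The new content is in parts 2 and 3. Their proof carries out a two-step plan proposed in \cite[Section 2]{BHY2}: first reduce to one of the algebras $\cB_v$, and then work inside that algebra. The first step, in Section~\ref{sec:wave}, is the main one. The second, in Section~\ref{sec:nil}, adapts Dixmier's treatment of the Weyl algebra \cite{Dix}. In Section~\ref{sec:rank} we extend the necessity half of Theorem~\ref{wilson} to every rank, and in Section~\ref{sec:disc} we return to the conjectures of \cite{KR}.

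\subsection{Notation}

Coefficients of operators are meromorphic on a disc, and eigenfunctions are holomorphic on a product of discs. Discs are shrunk whenever convenient; by Schur's description of centralizers, this does not enlarge the centralizer of $L$. Kernels are taken on a disc free of singular points. We write $\pa$ for $\pa_x$, and $F((\pa^{-1}))$ for the ring of formal pseudo-differential operators with coefficients in $F$. Inspection of leading terms shows that a pseudo-differential operator commuting with a non-constant function is itself a function. The skew field of fractions of $\cD$ is denoted by $\cQ$.

Following \cite{KR}, $\cA_\psi$ is the algebra of operators $a$ in $x$ such that $a\psi=a^\flat\psi$ for some operator $a^\flat$ in $z$. The first equation of \eqref{bisp} forces the functions $\psi(\cdot,z)$ to span a space of infinite dimension. So no non-zero operator in $z$ kills $\psi$, and $a\mapsto a^\flat$ is a well-defined anti-homomorphism. In the same way, the second equation makes it injective.

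\section{The Operators $M$ and $P$}

We have $g(D)t=t\,g(D+1)$ for any polynomial $g$, and
\begin{equation}\label{rel}
[D,t]=t,\qquad [D,Y]=-Y,\qquad tY=v(D),\qquad Yt=v(D+1).
\end{equation}
It follows that
\begin{equation}\label{decomp}
\cB=\bigoplus_{k\ge0}t^k\C[D]\ \oplus\ \bigoplus_{k>0}Y^k\C[D],
\end{equation}
and that \eqref{rel} are defining relations. Thus $\cB$ is a generalized Weyl algebra of the kind studied in \cite{BJ,Ho}. Any element of $\cD$ can be brought into $\cB$ by multiplying it by a non-zero polynomial in $t$, on whichever side we choose. Hence $\cQ$ is also the skew field of fractions of $\cB$, and $\Gamma$ acts on it.

The polynomial $v^*(D):=(-1)^dv(1-D)$ is again non-resonant, and
\begin{equation}\label{symm}
(t,D,Y)\mapsto(Y,-D,(-1)^dt)
\end{equation}
is an isomorphism $\cB_{v^*}\to\cB_v$. So every basic pair is the image of $(t,D)$ under an isomorphism from $\cB_v$ or $\cB_{v^*}$ onto $\cB_v$. Since $\ad p(t)$ lowers the order, it is locally nilpotent. The same is therefore true of $\ad p(Y)$ and $\ad p(M)$ on $\cB$.

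We begin with two lemmas. A basic pair is fixed for the rest of the section.

\begin{lemma}\label{intertwine}
Let $L,L_1\in\cD$ and $0\ne P\in\cQ$ satisfy $LP=PL_1$. Then $Ph(L_1)\in\cD$ for some non-zero polynomial $h$.
\end{lemma}

\begin{proof}
The right ideal $J:=\{a\in\cD\mid Pa\in\cD\}$ is non-zero, and $L_1J\subset J$. So left multiplication by $L_1$ is an endomorphism of the right $\cD$-module $\cD/J$. This module is finite dimensional over $\C(t)$. Its endomorphisms are the rational solutions of a linear differential system, so they form a finite dimensional algebra over $\C$. Hence $h(L_1)\in J$ for some $h\neq0$.
\end{proof}

The second lemma is a form of Kashiwara's lemma for $\cB$.

\begin{lemma}\label{modules}
Let $J$ be a left ideal of $\cB$ containing a non-zero polynomial $h(M)$. Then $\cB/J$ is the direct sum of the generalized eigenspaces of $M$, and these are submodules. Moreover, $\cB/J$ embeds in a finite direct sum of modules $\cB/\cB(M-\lambda_i)$.
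\end{lemma}

\begin{proof}
The first assertion follows from the identity $a^kb=\sum_j\binom kj(\ad a)^j(b)\,a^{k-j}$, applied with $a=h(M)$ and with $a=M-\lambda$.

For the second, we may transport the problem by an isomorphism and replace $(M,H)$ by $(t,D)$. Let $V$ be the generalized eigenspace for $\lambda$, and let $V_0$ be the kernel of $t-\lambda$ on $V$.

If $\lambda\ne0$, then $(t-\lambda)^kD^k$ acts on $V_0$ as the non-zero scalar $k!(-\lambda)^k$. Induction on the power of $t-\lambda$ that kills a vector gives $V=\bigoplus_k D^kV_0$, with $D^k$ injective on $V_0$. The powers of $D$ span $\cB/\cB(t-\lambda)$. So $V$ is a direct sum of copies of that module, and the sum is finite because $V$ is cyclic.

If $\lambda=0$, then $V_0$ is a module over $Z:=\C[D]/(v(D+1))$. By non-resonance,
\[
t^kY^k=v(D)v(D-1)\cdots v(D-k+1)
\]
is a unit of $Z$. As before, $V=\bigoplus_kY^kV_0$, with $Y^k$ injective on $V_0$. Since $\cB/\cB t=\bigoplus_kY^kZ$, this says that $V\cong(\cB/\cB t)\otimes_ZV_0$. As $V$ is cyclic, $V_0$ is finitely generated over $Z$. It is therefore a finite sum of cyclic $Z$-modules, each of which embeds in $Z$. Tensoring with the free $Z$-module $\cB/\cB t$ gives the required embedding.
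\end{proof}

\begin{proposition}\label{divisors}
For non-zero $P\in\cD$ the following are equivalent:
\begin{enumerate}
\item[(a)] $R_{P,M}\ne\C$;
\item[(b)] $h(M)=QP$ for some $Q\in\cD$ and some non-zero polynomial $h$;
\item[(c)] $\ker P$ has the form \eqref{kernel}.
\end{enumerate}
Every space of the form \eqref{kernel} is the kernel of an element of $\cD$.
\end{proposition}

\begin{proof}
Suppose that $p\in R_{P,M}$ is non-constant, and put $L:=Pp(M)P^{-1}$. Apply Lemma~\ref{intertwine} to the equation $p(M)P^{-1}=P^{-1}L$. It gives $h_1(p(M))P^{-1}=P^{-1}h_1(L)\in\cD$ for some $h_1\ne0$, which is (b). Conversely, (b) implies
\begin{equation}\label{conductor}
h\,\C[s]\subset R_{P,M},
\end{equation}
and hence (a).

Given $b_i$ and $\lambda_i$, consider the left ideal
\begin{equation}\label{ideal}
\{a\in\cD\mid ab_i\in\cD(M-\lambda_i)\text{ for all }i\}.
\end{equation}
It contains $\prod_i(M-\lambda_i)^k$ for large $k$, so its generator $P$ satisfies (b). The map $1\mapsto(b_i)$ is an injection of differential modules $\cD/\cD P\to\bigoplus_i\cD/\cD(M-\lambda_i)$. It therefore induces a surjection on local solutions, which is \eqref{kernel}. This proves the last assertion. Since an operator is determined by its kernel up to a function factor on the left, it also shows that (c) implies (b).

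Finally, assume (b) and apply Lemma~\ref{modules} to $J=\cB\cap\cD P$. Let $(b_i)$ represent the image of $1$ under the embedding. Clearing denominators shows that $\cD P$ is the ideal \eqref{ideal}, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part 1]
Let $r=\ord M$. Choose a basis $\varphi_1,\dots,\varphi_r$ of $\ker(M-s)$ with initial data independent of $s$. Because $[H,M]=M$, the operator $H+s\pa_s$ sends solutions of $M\varphi=s\varphi$ to solutions. For $\varphi=\sum c_j(s)\varphi_j$, the second equation of \eqref{basic} thus becomes a first order linear system for the $c_j$. It has non-zero solutions near any $s\neq0$.

The algebra $\cB$ is generated by $M$, $H$ and an element $M'$ for which $M'M$ is a polynomial $g(H)$. Since $M'\varphi=s^{-1}g(-s\pa_s)\varphi$, we have $\cB\subset\cA_\varphi$. In particular $t\in\cA_\varphi$, so $\varphi$ is bispectral, and $\flat$ extends to $\cQ$.

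The remaining argument is that of \cite[Theorem 3.2]{BHY2}. By Proposition~\ref{divisors}, $P\in\cD$ and $h(M)=QP$. So $P\varphi\ne0$. Write $P=g_1^{-1}P_0$ and $Q=Q_0g_2^{-1}$, with $P_0,Q_0\in\cB$ and with $g_1,g_2\in\C[t]$ non-constant. Then $g:=g_1g_2$ satisfies
\begin{equation}\label{flip}
g=P_0\,h(M)^{-1}Q_0,\qquad\text{so}\qquad g^\flat=Q_0^\flat\,h(s)^{-1}P_0^\flat .
\end{equation}
Using $P_0\varphi=P_0^\flat\varphi$, we obtain
\[
P_0^\flat Q_0^\flat h(s)^{-1}(P_0\varphi)=P_0^\flat g^\flat\varphi=g(t)\,P_0\varphi .
\]
The same equation holds for $P\varphi$. On the other side, $Pp(M)P^{-1}$ multiplies $P\varphi$ by $p(s)$ for every $p\in R_{P,M}$. This operator has order $r\deg p$, so the rank is $r$ by \eqref{conductor}.
\end{proof}

\section{The Wave Operator}\label{sec:wave}

In this section $\cA$ is any algebra of differential operators in $x$ that contains a non-constant function $\theta$ and an operator $L$ of order $N>0$, and on which $\ad L$ is locally nilpotent. Let $\cC$ be the subalgebra of functions in $\cA$. We will prove

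\begin{theorem}\label{order}
After a change of variable and conjugation by a function, the following hold.
\begin{enumerate}
\item $\cA\subset\cD$ and $\cC\subset\C[t]$. For each $a\in\cD$ there is a non-zero $c\in\cC$ with $ca\in\cA$ and $ac\in\cA$.
\item There are a monic non-resonant polynomial $v$ and non-zero $q_1,q_2\in\C[t]$ such that
\[
\cA\,q_1\subset\cB_v,\qquad q_1\,\cB_v\,q_2\subset\cA .
\]
\end{enumerate}
\end{theorem}

We first arrange that $L=\pa^N+O(\pa^{N-2})$, with $L=\pa$ if $N=1$. Then $L$ has a \emph{wave operator}
\[
K=1+\sum_{k\ge1}a_k(x)\pa^{-k},\qquad LK=K\pa^N .
\]
Put $\cE:=\C[x]((\pa^{-1}))$. The first lemma is Wilson's argument \cite{W}. We repeat it because we need the recursion that it produces.

\begin{lemma}\label{wave}
For any wave operator $K$ we have $K^{-1}\cA K\subset\cE$. Moreover $\cC\subset\C[x]$, and $K$ has rational coefficients.
\end{lemma}

\begin{proof}
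We have $[\pa^N,b]=\sum_{i+j=N-1}\pa^ib'\pa^j$, where the prime differentiates coefficients. The map $b\mapsto\sum\pa^ib\,\pa^j$ is injective and commutes with the prime. So $(\ad\pa^N)^mb=0$ implies $b^{(m)}=0$. This gives the first assertion, and the second follows by taking leading coefficients.

Now write $K^{-1}\theta K=\sum_{j\ge0}e_j\pa^{-j}$. The $e_j$ are polynomials, with $e_0=\theta$ and $e_1=0$. Comparing coefficients of $\pa^{-k-1}$ in $\theta K=K\sum e_j\pa^{-j}$ gives, with $a_0=1$,
\begin{equation}\label{recursion}
k\,\theta'a_k=\sum_{i<k}\ \sum_{j+l=k+1-i}\binom{-i}{l}a_i\,e_j^{(l)} .
\end{equation}
Hence every $a_k$ is rational.
\end{proof}

\begin{lemma}\label{power}
After a translation of $x$, the fraction field of $\cC$ is $\C(t)$, where $t=x^d$ and $d$ divides $N$. Part 1 of Theorem~\ref{order} holds for this $t$.
\end{lemma}

\begin{proof}
By the polynomial form of L\"uroth's theorem, the fraction field of $\cC$ is $\C(t)$ for a polynomial $t(x)$, say of degree $d$. Then $\cC\subset\C(t)\cap\C[x]=\C[t]$.

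If $a=e\,\pa_t^n+\cdots$ lies in $\cA$, then $(\ad\theta)^na=\pm n!\,e\,(d\theta/dt)^n$ lies in $\cC$. Hence $e\in\C(t)$. In particular, the first order operator $a_*:=(\ad\theta)^{N-1}L$ is a $\C(t)$-multiple of $\pa_t+g$, for some function $g(x)$. For $a\in\cA$ of order $n$, there are non-zero $c_1,c_2\in\cC$ such that $c_1a-c_2a_*^n$ has lower order. Induction on $n$ gives
\begin{equation}\label{localize}
\{c^{-1}a\mid 0\ne c\in\cC,\ a\in\cA\}=\C(t)[\pa_t+g].
\end{equation}

The leading coefficient of $L$ with respect to $\pa_t$ is $t'(x)^N$, so this is a polynomial in $t$. Consequently, a fibre of $t$ that contains one critical point consists entirely of critical points. Such a fibre has $k\le d/2$ points, and it accounts for $d-k\ge d/2$ of the $d-1$ zeros of $t'$. If $d>1$, there is therefore exactly one such fibre, and it has $k=1$. So we may take $t=x^d$.

Write $L=\sum c_i(t)(\pa_t+g)^i$. The operator $\tilde L:=\sum c_i(t)\pa_t^i$ has leading term $\pa^N$ and is invariant under $x\mapsto\zeta x$ for $\zeta^d=1$. Hence $d\mid N$, and the coefficient of $\pa^{N-1}$ in $\tilde L$ lies in $x^{-1}\C(t)$. The corresponding coefficient of $L$ is obtained by adding $Nt'g$, and it is zero. So $g\in\C(t)$, and the ring \eqref{localize} is $\cD$.

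Finally, for $c\in\cC$ and $a\in\cA$ we have $ac^k=\sum_j\binom kjc^{k-j}(-\ad c)^ja\in c\cA$ when $k>\ord a$. Thus denominators can also be cleared on the right.
\end{proof}

From now on, \emph{invariant} means fixed by the group $\Z_d$ of substitutions $x\mapsto\zeta x$. Since $L$ and $\pa^N$ are invariant, we may average $K$ over $\Z_d$ and assume that $K$ is invariant. The ring $\C[t]$ is finite over $\cC$ and has the same fraction field. So there is a non-zero $q\in\C[t]$ with $q\,\C[t]\subset\cC$.

The function $t$ need not belong to $\cA$. The next lemma replaces $K$ by an operator for which it behaves as though it did.

\begin{lemma}\label{lattice}
After conjugating $\cA$ by a rational function that normalizes $\cD$, there is an invariant $K_1=1+O(\pa^{-1})$ in $\C(x)((\pa^{-1}))$ such that
\begin{equation}\label{K1}
K_1^{-1}tK_1\in\cE,\qquad K_1^{-1}\cA\,q\,K_1\subset\cE .
\end{equation}
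The coefficient of $\pa^{-k}$ in $K_1$ lies in $x^{-k}\C[x]$. Moreover,
\begin{equation}\label{laurent}
\cA\,q\subset\C[t,t^{-1}][D].
\end{equation}
\end{lemma}

\begin{proof}
Consider the right $\cE$-module $\cN:=\sum_{i\ge0}t^iK\cE$. By Lemma~\ref{wave}, $\cA K\cE\subset K\cE$. Hence
\begin{equation}\label{sandwich}
q\cN\subset K\cE\subset\cN,\qquad t\cN\subset\cN,\qquad \cA\,q\,\cN\subset\cN .
\end{equation}
The leading coefficients of elements of $\cN$, together with zero, form a $\C[x]$-submodule of $q^{-1}\C[x]$. Let $c(x)$ generate it. Since $\cN$ is stable under $\Z_d$, the function $c$ transforms by a character of $\Z_d$.

Take an element of $\cN$ of order zero with leading coefficient $c$, and project it onto the eigenspace of this character. The result has the form $cK_1$, with $K_1=1+O(\pa^{-1})$ invariant. The order of any element of $\cN$ can be lowered by subtracting $cK_1p(x)\pa^n$, for a suitable polynomial $p$ and integer $n$. Iterating gives $\cN=cK_1\cE$. Replace $\cA$ by $c^{-1}\cA c$. This preserves $\cC$, and it preserves $\cD$ because $xc'/c\in\C(t)$. Now \eqref{K1} follows from \eqref{sandwich}.

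Write $K_1^{-1}tK_1=\sum e_j\pa^{-j}$ and $K_1=\sum a_k\pa^{-k}$. Then \eqref{recursion} holds with $\theta=x^d$. An invariant monomial $x^i\pa^{-j}$ with $i\ge0$ and $j>0$ has $i+j\ge d$. So $e_j\in x^{d-j}\C[x]$ for every $j$. If $a_i\in x^{-i}\C[x]$ for $i<k$, the right side of \eqref{recursion} lies in $x^{d-k-1}\C[x]$. Hence $a_k\in x^{-k}\C[x]$. Finally, $\cA q\subset K_1\cE K_1^{-1}$ consists of invariant differential operators with coefficients in $\C[x,x^{-1}]$, which is \eqref{laurent}.
\end{proof}

It remains to study the point $x=0$. Give $x$ the weight $1/d$ and $\pa$ the weight $-1/d$, and expand all coefficients at $x=0$. An invariant operator involves only integer weights. The homogeneous operators $\sum_{j\le n}c_jx^j\pa^j$ of weight zero form the field $\C((D^{-1}))$, because $D^j$ has leading term $d^{-j}x^j\pa^j$. So the invariant pseudo-differential operators whose weights are bounded below form a subring of the skew field
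\[
\cG:=\Big\{\sum_{k\ge k_0}t^kg_k(D)\ \Big|\ g_k\in\C((D^{-1}))\Big\},\qquad g(D)\,t=t\,g(D+1).
\]
Put $u:=\pa^{-d}$. This is $t$ times a rational function of $D$, so $g(D)u=u\,g(D+1)$. We obtain subrings
\[
\cO:=\Big\{\sum_{k\ge k_0}u^kg_k\ \Big|\ g_k\in\C[D]\Big\}\ \subset\
\cF:=\Big\{\sum_{k\ge k_0}u^kg_k\ \Big|\ g_k\in\C(D)\Big\}\ \subset\ \cG ,
\]
and $\cF$ is a skew field. An invariant element of $\cE$ has weights bounded below, and only finitely many terms of each weight $k$. These terms are multiples of $(x^i\pa^i)u^k$ with $i\ge0$. So every such element lies in $\cO$.

\begin{definition}
An element $W=W_0(D)+O(t)$ of $\cG$, with $W_0\ne0$, is \emph{admissible} if
\begin{enumerate}
\item $T:=W^{-1}tW$ lies in $\cO$, and $T=u\,w(D)+O(u^2)$ with $\deg w=d$;
\item $W^{-1}\cA\,qt^m\,W\subset\cO$ for some $m\ge0$.
\end{enumerate}
\end{definition}

By Lemma~\ref{lattice}, $K_1$ is admissible. Indeed, all its weights are non-negative. Also, the weight one part of $K_1^{-1}tK_1$ is a combination of the terms $(x^i\pa^i)u$ with $0\le i\le d$, and the last of these has coefficient $1$.

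The next step is the classical shearing transformation at a regular singular point, applied to $T$ as an operator in $u$.

\begin{lemma}\label{shear}
There is an admissible $W$ for which $w$ is non-resonant.
\end{lemma}

\begin{proof}
Let $W$ be admissible, and suppose that some class modulo $\Z$ contains two different roots of $w$. Let $\mu$ be the largest root in that class. The ring $\cO$ acts on $u^\mu\C((u))$, with $D$ acting as $u\,d/du$. Since $w(\mu)=0$ and $w(\mu+k)\ne0$ for $k\ge1$, the equation $T\eta=0$ has a solution $\eta=u^\mu(1+O(u))$. Put
\[
U:=D-\frac{u}{\eta}\frac{d\eta}{du}=D-\mu+O(u)\in\cO .
\]
Dividing each term of $T$ on the right by $U$ gives $T=T_1U+\rho$, with $T_1\in\cO$ and $\rho\in\C[[u]]$. Applying this to $\eta$ shows that $\rho=0$.

Let $\tilde W:=WU^{-1}$. Then
\[
\tilde W^{-1}t\tilde W=UT_1=u\,w(D)\,\frac{D-\mu+1}{D-\mu}+O(u^2),
\]
and for $a\in\cA$,
\[
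\tilde W^{-1}a\,qt^{m+1}\tilde W=U\,(W^{-1}a\,qt^mW)\,T_1\in\cO .
\]
So $\tilde W$ is admissible, and one copy of the root $\mu$ has been replaced by $\mu-1$. After finitely many steps, every root equals the smallest root in its class.
\end{proof}

\begin{lemma}\label{euler}
If $W$ is admissible and $w$ is non-resonant, then $\Delta:=W^{-1}DW$ lies in $\cO$.
\end{lemma}

\begin{proof}
By Lemma~\ref{power}, $D=c^{-1}a\,qt^m$ for some $a\in\cA$ and some non-zero $c\in\C[t]$. So $\Delta\in c(T)^{-1}\cO\subset\cF$. Since $W_0(D)$ commutes with $D$,
\[
\Delta=D+\sum_{k\ge1}u^kg_k(D),\qquad g_k\in\C(D).
\]
Suppose that some $g_k$ has a pole, and take the least such $k$. The coefficient of $u^{k+1}$ in the identity $[\Delta,T]=T$ shows that
\[
g_k(D+1)\,w(D)-w(D+k)\,g_k(D)
\]
is a polynomial. Choose a class modulo $\Z$ that contains a pole of $g_k$. Let $\mu_1$ and $\mu_2$ be the smallest and largest poles in it. Regularity at $\mu_1-1$ forces $w(\mu_1-1)=0$, and regularity at $\mu_2$ forces $w(\mu_2+k)=0$. These two roots differ by a positive integer, which is a contradiction.
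\end{proof}

\begin{proof}[Proof of Theorem~\ref{order}]
Only part 2 remains. Take $W$ as in Lemma~\ref{shear}, so that $\Delta=D+O(u)$ lies in $\cO$. Since $[D,u^kg(D)]=k\,u^kg(D)$, the equation $\Delta V=VD$ can be solved term by term for $V=1+O(u)$ in $\cO$. This $V$ is a unit of $\cO$. Replacing $W$ by $WV$ preserves admissibility and the polynomial $w$, and makes $W$ commute with $D$.

Now $[D,T]=T$, so $T=u\,w(D)$ exactly. It follows that
\[
Wu^{-1}W^{-1}=w(D)t^{-1}=t^{-1}w(D-1).
\]
Let $v(D)$ be the monic multiple of $w(D-1)$, and let $Y=t^{-1}v(D)$. Then $W\cO W^{-1}$ consists of the series $\sum_{k\ge k_0}Y^{-k}g_k(D)$ with polynomial $g_k$. Put $q_1:=qt^m$. By \eqref{laurent} and admissibility, an element of $\cA q_1$ has finitely many homogeneous components, and its component of weight $k$ lies in
\[
t^k\C[D]\cap Y^{-k}\C[D].
\]
By \eqref{decomp}, this intersection is contained in $\cB_v$ for every $k$. Thus $\cA q_1\subset\cB_v$.

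For the other inclusion, consider the left $\cA$-module $I:=\cA q_1\cB_v\subset\cB_v$. By \eqref{decomp}, the principal symbols of its elements, taken in the variable $x$, are polynomials in $x$ and $\xi$. They span a module over $\C[\theta(x),\xi^N]$. This module is finitely generated, because $\C[x,\xi]$ is finite over that ring. By induction on the order, $I$ is finitely generated over $\cA$. By part 1, some non-zero $q_2\in\cC$ multiplies each generator on the right into $\cA$. Then $q_1\cB_vq_2\subset Iq_2\subset\cA$.
\end{proof}

\section{Ad-Nilpotent Elements}\label{sec:nil}

In this section $\cA$ is any subalgebra of $\cQ$ such that
\begin{equation}\label{equiv}
c_1\cA c_2\subset\cB,\qquad c_3\cB c_4\subset\cA
\end{equation}
for some non-zero $c_i\in\cQ$. We suppose that $L\in\cA\setminus\C$ and that $\ad L$ is locally nilpotent on $\cA$. These hypotheses are preserved when an element of $\Gamma$ is applied to $\cA$ and $L$.

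\begin{theorem}\label{dixmier}
There are $\sigma\in\Gamma$, $M\in\{\sigma(t),\sigma(Y)\}$ and a non-zero $P\in\cQ$ such that the centralizer of $L$ in $\cA$ is contained in $P\,\C[M]\,P^{-1}$.
\end{theorem}

\begin{note}
The method is that of Dixmier \cite{Dix} and, in the commutative setting, of Rentschler \cite{R}. Dixmier's results were extended to the algebras $\cB$ by Bavula and Jordan \cite{BJ}, and to domains Morita equivalent to the Weyl algebra by Berest and Wilson \cite{BW}. We give a full proof because we can assume only \eqref{equiv}.
\end{note}

Let $\Z_d$ act on $\C[x,\xi]$ by $(x,\xi)\mapsto(\zeta x,\zeta^{-1}\xi)$, and let $S$ be the ring of invariants. Using \eqref{decomp}, identify $\cB$ with $S$ as a vector space by
\[
t^kD^j\mapsto x^{dk}(x\xi)^j,\qquad Y^kD^j\mapsto\xi^{dk}(x\xi)^j .
\]
Give $x$ and $\xi$ degrees $\alpha,\beta\ge0$, not both zero. Each non-zero $b\in\cB$ then has a degree $\deg_{\alpha,\beta}b$ and a leading form $\bar b\in S$. By \eqref{rel}, degrees add and leading forms multiply under products. Both notions therefore extend to $\cQ$. Furthermore,
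\[
\deg_{\alpha,\beta}[a,b]\le\deg_{\alpha,\beta}a+\deg_{\alpha,\beta}b-\alpha-\beta,
\]
and the part of $[a,b]$ of that degree is
\[
\{\bar a,\bar b\}:=\tfrac1d(\bar a_\xi\bar b_x-\bar a_x\bar b_\xi).
\]
For the generators this is read off from \eqref{rel}, and it extends to $\cB$ and $\cQ$ by the Leibniz rule. On $\cD$, the function $\deg_{0,1}$ is the order.

For non-zero $a\in\cA$, \eqref{equiv} shows that $\bar c_1\bar c_2\bar a^k$ is a polynomial for every $k$. Hence $\bar a$ is a polynomial, and so
\begin{equation}\label{polysymbol}
\bar a\in S .
\end{equation}

\begin{lemma}\label{form}
For positive integers $\alpha,\beta$, the form $\bar L$ is a constant multiple of a power of one of
\[
x,\qquad \xi,\qquad \xi-\gamma x^k,\qquad x-\gamma\xi^k\qquad(\gamma\ne0,\ k\ge1).
\]
\end{lemma}

\begin{proof}
We may assume that $\bar L$ is non-constant and that $\alpha,\beta$ are coprime. Let $\bar\cA\subset S$ be the algebra spanned by the leading forms of elements of $\cA$, and let $\delta:=\{\bar L,\cdot\}$. For $a\in\cA$, $\delta^k\bar a$ is either zero or the leading form of $(\ad L)^ka$. So $\delta$ is locally nilpotent on $\bar\cA$. The function $\nu(g):=\max\{k\mid\delta^kg\ne0\}$ is additive on products. It extends to the fraction field of $\bar\cA$, where it satisfies $\nu(\delta g)\le\nu(g)-1$.

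If $0\neq g\in S$, then $\bar c_3\bar c_4g^k\in\bar\cA$ for all $k$, and so $\nu(g)\ge0$. Now let $g$ be a polynomial that transforms by a character of $\Z_d$. Then $\delta g$ transforms in the same way, and $\delta g/g=\delta(g^d)/(d\,g^d)$. Hence $\nu((\delta g)^d)\le\nu(g^d)-d$ whenever $\delta g\ne0$. As $\nu$ is non-negative on $S\setminus\{0\}$, some power of $\delta$ kills $g$. Thus $\delta$ is locally nilpotent on all of $\C[x,\xi]$, and $\nu$ is defined and additive there.

Since $\nu(\bar L)=0$, every irreducible factor of $\bar L$ is killed by $\delta$. Any two of them therefore have zero Jacobian. They are weighted homogeneous, so Euler's identity shows that they are proportional. Hence $\bar L=cg^e$, where $g$ is $x$, $\xi$ or $\xi^\alpha-\gamma x^\beta$. In the last case,
\[
\nu(x)-1=\nu(\delta x)=(\alpha-1)\nu(\xi),\qquad
\nu(\xi)-1=\nu(\delta\xi)=(\beta-1)\nu(x).
\]
If $\alpha,\beta\ge2$, this gives $\nu(x)>\nu(\xi)>\nu(x)$. So $\alpha=1$ or $\beta=1$.
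\end{proof}

Put $m:=\deg_{1,0}L$ and $n:=\deg_{0,1}L$. By \eqref{polysymbol}, these are non-negative integers.

\begin{lemma}\label{reduce}
For all $\alpha,\beta$ we have $\deg_{\alpha,\beta}L=\max(m\alpha,n\beta)$. If $m\ge n>0$, then $n\mid m$, and some $\exp\ad p(t)$ lowers $m$ and preserves $n$. If $n\ge m>0$, then $m\mid n$, and some $\exp\ad p(Y)$ lowers $n$ and preserves $m$.
\end{lemma}

\begin{proof}
Write $L=b_1^{-1}b_2$ with $b_1,b_2\in\cB$. For every $(\alpha,\beta)$, $\bar L$ is the leading form of one fixed rational function, namely the quotient of the polynomials that correspond to $b_2$ and $b_1$. So the degree of $L$ is continuous in $(\alpha,\beta)$. Away from finitely many rational values of $\beta/\alpha$, the form $\bar L$ is a locally constant monomial. As $\beta/\alpha$ increases through one of these values, the monomial passes from the term of $\bar L$ with the highest power of $x$ to the term with the highest power of $\xi$.

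By Lemma~\ref{form}, each monomial is a pure power, and any actual change is from a positive power of $x$ to a positive power of $\xi$. So there is at most one change, and the formula for the degree follows. If $m,n>0$ there is exactly one change. At that point $\bar L$ is a multiple of $(\xi-\gamma x^k)^n$ with $m=kn$, or of $(x-\gamma\xi^k)^m$ with $n=km$.

Suppose that $m\ge n>0$, so that $\bar L=c(\xi-\gamma x^k)^n$ for $(\alpha,\beta)=(1,k)$. Invariance under $\Z_d$ forces $k+1=dj$ for some integer $j$. The automorphism $\tau:=\exp\ad(-\gamma t^j/j)$ acts by
\[
t\mapsto t,\qquad D\mapsto D+\gamma t^j,\qquad Y\mapsto t^{-1}v(D+\gamma t^j).
\]
It preserves $\deg_{1,k}$, and it acts on leading forms by $\xi\mapsto\xi+\gamma x^k$. So $\tau(L)$ has leading form $c\xi^n$. Applying what we have proved to $\tau(L)$, we find that its degrees $m',n'$ satisfy $n'=n$ and $m'<kn=m$. The other case follows by \eqref{symm}.
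\end{proof}

\begin{proof}[Proof of Theorem~\ref{dixmier}]
By Lemma~\ref{reduce} and induction on $m+n$, we may apply an element of $\Gamma$ and assume that $m=0$ or $n=0$. By \eqref{symm}, it is enough to treat $n=0$, with $M=t$.

The right $\cD$-module $\sum_kL^kc_2\cD$ is contained in $c_1^{-1}\cD$. Right ideals of $\cD$ are principal, so this module equals $P\cD$ for some non-zero $P\in\cQ$. It is stable under left multiplication by $L$, whence $P^{-1}LP\in\cD$. This operator has order $n=0$, so it is a non-constant element of $\C(t)$.

If $L_1\in\cA$ commutes with $L$, then $P^{-1}L_1P$ commutes with that function. It is therefore a function $p(t)\in\C(t)$. Conjugation does not change leading forms, so for $(\alpha,\beta)=(0,1)$ we have $p(x^d)=\bar L_1$. By \eqref{polysymbol}, $p$ is a polynomial.
\end{proof}

\section{Bispectrality}

We can now complete the proof of the main theorem. Let $\cA$ and $L$ be as in Section~\ref{sec:wave}. Theorem~\ref{order} supplies \eqref{equiv}, so Theorem~\ref{dixmier} applies. In particular,
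\begin{equation}\label{LP}
L=Pp(M)P^{-1}
\end{equation}
for a non-constant polynomial $p$. Since $L$ has positive order, so does $M$. Thus $M$ belongs to a basic pair $(M,H)$.

Multiplying $P$ on the right by a polynomial in $M$ does not change how it conjugates $\C[M]$. So by Lemma~\ref{intertwine} we may assume that $P\in\cD$. Then $p\in R_{P,M}$, and Proposition~\ref{divisors} shows that $\ker P$ has the form \eqref{kernel}. Dividing $P$ by its leading coefficient replaces $P\varphi$ and $\cR_{P,M}$ by equivalent objects, so we need not insist that $P$ be monic.

\begin{proof}[Proof of Theorem~\ref{main}, part 3]
Let $\cA$ be the algebra of all differential operators killed by some power of $\ad L$. It contains $\theta$ and the whole centralizer of $L$. By Theorem~\ref{dixmier}, the centralizer is contained in $\cD\cap P\,\C[M]\,P^{-1}=\cR_{P,M}$. This algebra is commutative and contains $L$, so the two are equal. By part 1, $L$ is bispectral.
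\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part 2]
Let $\psi$ satisfy \eqref{bisp}, and take $\cA=\cA_\psi$. The derivation $\ad L$ is locally nilpotent on $\cA$, because $\ad f(z)$ lowers the order of operators in $z$. So we have \eqref{LP} with $P\in\cD$. By Lemma~\ref{intertwine} there are $Q\in\cD$ and a non-zero polynomial $h$ with
\[
QP=h(p(M)),\qquad PQ=h(L).
\]
Define $\varphi:=h(f(z))^{-1}Q\psi$. Then
\begin{equation}\label{phi}
P\varphi=\psi,\qquad p(M)\varphi=f(z)\varphi .
\end{equation}

By part 1 of Theorem~\ref{order}, $\cQ$ is the skew field of fractions of $\cA$. So $\flat$ extends to an anti-homomorphism from $\cQ$ to the pseudo-differential operators in $z$. Put $b^*:=(PbP^{-1})^\flat$. Since $p(M^*)=f(z)$, the element $M^*$ commutes with $f$. It is therefore a non-constant function $s(z)$, which we take as the new spectral variable. The relation $[H,M]=M$ becomes $[s,H^*]=s$. So $H^*+s\pa_s$ commutes with $s$, and
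\[
M^*=s,\qquad H^*=-s\pa_s+g(s)
\]
for some function $g$.

We claim that $b\varphi=b^*\varphi$ for $b=M$ and $b=H$. The operator $a:=PbQ$ lies in $\cD$, and $a^\flat=h(f)b^*$ is a differential operator. Choose a non-zero $c\in\cC$ with $ca\in\cA$. Then
\[
ca\psi=a^\flat c^\flat\psi=c\,a^\flat\psi,
\]
so $a\psi=a^\flat\psi$. By \eqref{phi}, this says that $P$ kills $\chi:=b\varphi-b^*\varphi$. Hence $h(p(M))\chi=0$.

On the other hand, $[p(M),b]$ is a polynomial in $M$, and $[b^*,f]$ is a function of $z$. So \eqref{phi} also gives $(p(M)-f(z))^2\chi=0$. The polynomials $h(X)$ and $(X-f(z))^2$ are coprime for generic $z$. Therefore $\chi=0$, as claimed.

Finally, write $\varphi=e(s)\varphi_0$, where $e\ne0$ solves $se'=ge$. Then $\varphi_0$ satisfies \eqref{basic}, and $\psi=e(s)P\varphi_0$.
\end{proof}

\section{True Rank}\label{sec:rank}

As in \cite{KR}, the \emph{true rank} of an operator is the rank of its centralizer. For the data supplied by part 3 of Theorem~\ref{main}, the true rank of $L$ is $\ord M$. We show first that Wilson's condition on the spectral curve is necessary in every rank.

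\begin{corollary}\label{cusps}
The centralizer of a bispectral operator is isomorphic to a subalgebra $R\subset\C[s]$ of finite codimension, and the normalization map $\C\to\operatorname{Spec}R$ is bijective. That is, the spectral curve is rational and has only cusps.
\end{corollary}

\begin{proof}
Take $R=R_{P,M}$, and let $h=\prod(s-\lambda)^{k_\lambda}$ satisfy $h(M)\in J:=\cB\cap\cD P$. The codimension is finite by \eqref{conductor}. By Lemma~\ref{modules}, the class of $1$ in $\cB/J$ is a sum $\sum e_\lambda$, where $e_\lambda$ is killed by $J$ and by $(M-\lambda)^{k_\lambda}$.

Suppose that $p$ is congruent to a constant $c_\lambda$ modulo $(s-\lambda)^{k_\lambda}$ for each $\lambda$. Then the class of $p(M)$ is $\sum c_\lambda e_\lambda$, which is killed by $J$. So $Jp(M)\subset J$, and $p\in R$. Polynomials of this kind separate the points of $\C$.
\end{proof}

Next we extend the classification for prime order \cite{H1} to prime true rank and arbitrary order.

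\begin{corollary}
Let $L$ be bispectral, with true rank a prime $r$. Then $L$ is equivalent to an element of $\cR_{P,M}$, where $M$ is a Bessel operator $Y$ of order $r$ or a generalized Airy operator of order $r$.
\end{corollary}

\begin{proof}
Take the data from part 3 of Theorem~\ref{main}, and apply Lemma~\ref{reduce} to the element $M$ of the algebra $\cB$. The automorphisms $\exp\ad p(t)$ are conjugations by the functions $e^{p(t)}$, and they preserve $\cD$. So we may assume that $m<n=r$.

If $m=0$, then $M\in\C[Y]$. A basic operator generates its own centralizer in $\cB$, because $t$ does. Hence $M$ is linear in $Y$, and we may replace it by $Y$.

If $m>0$, then $m\mid r$, so $m=1$. The monomial $x^m$ is a leading form of $M$ and is therefore invariant, which gives $d=1$. After conjugation by a power of $t$, we have $Y=\pa_t$. Since $\deg_{r,1}M=r$, it follows that $M=ct+p(\pa_t)$ with $c\ne0$ and $\deg p=r$. This is equivalent to a constant multiple of a generalized Airy operator.
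\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{Examples}

The first example illustrates Lemma~\ref{lattice}. Let $\psi=(1-\frac1{xz})e^{xz}$ and $\cA=\cA_\psi$. Then
\[
L=\pa^2-2x^{-2},\qquad K=1-x^{-1}\pa^{-1},\qquad \cC=\C[x^2,x^3],
\]
so $d=1$ and $q=x^2$. The right ideal $x\cN$ of $\cE$ contains
\[
x(x-\pa^{-1})-(x-\pa^{-1})x=-\pa^{-2},
\]
which is a unit. Thus $\cN=x^{-1}\cE$, and we may take $c=x^{-1}$ and $K_1=1$. The data of Theorem~\ref{main} are $M=\pa$, $\lambda_1=0$ and $b_1=x$, giving $P=\pa-x^{-1}$.

For a basic operator that involves both $d>1$ and a non-trivial automorphism, take $v(D)=(D-\mu_1)(D-\mu_2)$ and $\sigma=\exp\ad(Y^2/2)$. Then $H=\sigma(D)=D+Y^2$, and
\[
M=\sigma(t)=v(D+Y^2)\,Y^{-1}=Y^3+(2D+2-\mu_1-\mu_2)\,Y+t .
\]
This operator has order six. An example of the same order with $d=3$ appears in \cite{BHY2}.

\subsection{The Generalized Airy Case}

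Let $L_0=\pa^r-a_{r-2}\pa^{r-2}-\dots-a_1\pa-x$. Let $\flat$ be the anti-involution of the Weyl algebra that exchanges $x$ with $L_0$ and fixes $\pa$. For $f\in\ker L_0$, put $\hat f(x,z):=f(x+z)$. For a space $C$ of finitely supported distributions in $z$, let $V_C$ be the span of all $c(\hat f)$ with $c\in C$ and $f\in\ker L_0$. The space $C$ is \emph{homogeneous} if it has a basis of distributions each supported at one point.

The next statement contains the conjectures of \cite{KR} on homogeneous spaces of distributions. Bispectrality for conditions of higher order is due to \cite{BHY1,BHY2}.

\begin{corollary}
For a non-zero element $T$ of the Weyl algebra, the following are equivalent:
\begin{enumerate}
\item[(a)] $R_{T,L_0}\ne\C$;
\item[(b)] $R_{T^\flat,L_0}\ne\C$;
\item[(c)] $\ker T=V_C$ for a finite dimensional homogeneous space $C$.
\end{enumerate}
In that case $C^\beta:=\{c\mid T^\flat c(\hat f)=0\text{ for all }f\in\ker L_0\}$ is finite dimensional and homogeneous, and $\ker T^\flat=V_{C^\beta}$.
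\end{corollary}

\begin{proof}
Apply Proposition~\ref{divisors} with $t=x$, $v(D)=D$ and $M=-L_0$. Modulo $\cB(L_0-\lambda)$, every element of the Weyl algebra is a polynomial $p(\pa)$. Also, $p(\pa)f(x+\lambda)=p(\pa_z)\hat f|_{z=\lambda}$. So (a) is equivalent to (c).

If (a) holds, then $h(L_0)=Q_0\,g(x)^{-1}T$, with $Q_0$ in the Weyl algebra and with $g,h$ non-zero polynomials. As in \eqref{flip}, $g(L_0)=Q_0^\flat\,h(x)^{-1}T^\flat$, which gives (b). The converse follows because $\flat$ is an involution.

Hence $\ker T^\flat=V_{C'}$ for a finite dimensional homogeneous $C'$. For a basis $f_1,\dots,f_r$ of $\ker L_0$, the map $(c_1,\dots,c_r)\mapsto\sum c_j(\hat f_j)$ is injective \cite[Lemma 2.1]{KR}. It follows that $C^\beta=C'$.
\end{proof}

Let $\bar K_C$ be the Wronskian operator of $V_C$. If $c$ is supported at $\lambda$, every derivative of $c(\hat f_j)$ is a combination of the $f_j^{(k)}(x+\lambda)$, $0\le k<r$, with polynomial coefficients independent of $j$. The Wronskian of the $f_j$ is constant, so $\bar K_C$ has polynomial coefficients. Taking $T=\bar K_C$ gives
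\[
\bar K_C^{\,\flat}=\mu(x)\,\bar K_{C^\beta},\qquad 0\ne\mu\in\C(x),
\]
for every finite dimensional homogeneous $C$. This is the identity conjectured at the end of \cite{KR}.

\subsection{General Remarks}

The data in Theorem~\ref{main} are not unique. For example, $\pa^2$ is a polynomial in the basic operator $\pa$, with $d=1$. It is also $4Y$ for $d=2$ and $v(D)=D(D-\frac12)$. This is why the proof of part 3 uses the largest algebra on which $\ad L$ is locally nilpotent, while the proof of part 2 uses $\cA_\psi$.

Theorem~\ref{order} has a commutative counterpart, which suggested its statement. Bandman and Makar-Limanov \cite{BML} studied smooth affine surfaces with two independent actions of the additive group, and related triviality of the canonical class to an equation of the form $ty=v(D)$. In our setting the two actions are generated by $\ad L$ and $\ad\theta$. Their results are not used above.

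Finally, this paper concerns scalar operators that are differential in both variables. Recent classification results for polynomial eigenfunctions, where the spectral variable is discrete, are given in \cite{Ca,CS}. We make no claim about that problem or about matrix coefficients.

\end{document}
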